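\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\calD}{\mathcal D}
\newcommand{\calO}{\mathcal O}
\newcommand{\calL}{\mathcal L}
\newcommand{\calR}{\mathcal R}
\newcommand{\ee}{\mathbf e}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Baily--Borel compactifications with the singularities of GIT quotients}
\author{Claude}
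\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Baily--Borel compactification of the moduli space of cubic surfaces is also a GIT quotient, and hence the good moduli space of a smooth Artin stack. We determine which locally symmetric varieties share the latter property. For irreducible arithmetic groups in dimension at least three, it holds if and only if the compactification is of klt type, if and only if reflections generate a subgroup of finite index in the stabilizer of every boundary point. The singularities are then toric up to finite quotients. Only balls and type IV domains of bounded dimension occur. In type IV there are finitely many commensurability classes, and they exist exactly in dimensions at most $20$ and in dimension $22$. The period spaces of cubic threefolds and fourfolds have the property, and that of polarized $K3$ surfaces has it exactly in degrees $2$ and $4$.
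\end{abstract}

\maketitle

\section{Introduction}

The moduli space of cubic surfaces can be compactified by geometric invariant theory, by $K$-stability, and by the Baily--Borel construction applied to a ball quotient. The three results coincide \cite{ACT02,OSS}. Casalaina-Martin--Grushevsky--Hulek--Laza \cite{CGHL} studied this coincidence at the cusp, and showed that it does not extend to the Kirwan blowup and the toroidal compactification. For cubic threefolds, cubic fourfolds, and $K3$ surfaces of low degree, the GIT and Baily--Borel compactifications are distinct, but birational (see \cite{Loo03,ACT11,Laz10,Loo09,LO}). These examples raise a general question: when can a Baily--Borel compactification look like a GIT quotient?

We take this to mean that it is the good moduli space \cite{Alp} of a smooth Artin stack, of finite type over $\CC$ and with affine diagonal. This covers all GIT quotients of smooth projective varieties, and all $K$-moduli spaces of Fano varieties with unobstructed deformations.

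Throughout, $\calD$ is a bounded symmetric domain of dimension $n\ge3$, and $\Gamma\subseteq\Aut(\calD)$ is an irreducible arithmetic lattice such that $X=\calD/\Gamma$ is not compact. We write $X^*=\calD^*/\Gamma$ for the Baily--Borel compactification. A \emph{reflection} is an automorphism whose fixed locus has codimension one. For $\xi\in\calD^*-\calD$, let $W_\xi$ be the subgroup generated by the reflections in the stabilizer $\Gamma_\xi$. We call $\xi$ \emph{reflective} if $W_\xi$ has finite index in $\Gamma_\xi$.

A normal variety is \emph{of klt type} if it is klt for some effective boundary $\QQ$-divisor. We say it is \emph{toric up to finite quotients} if its completed local rings at closed points have the form $R^G$, where $R$ is the completion of a normal affine toric variety at its torus-fixed point, and $G$ is a finite group acting freely in codimension one.

\begin{teo}\label{T:main}
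The following are equivalent:
\begin{enumerate}
\item $X^*$ is the good moduli space of a smooth Artin stack;
\item $X^*$ is of klt type;
\item every boundary point is reflective;
\item $X^*$ is toric up to finite quotients.
\end{enumerate}
\end{teo}

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ follow quickly from theorems of Braun--Greb--Langlois--Moraga \cite{BGLM} and Braun \cite{Bra}. Our main task is the converse, for which we construct the toric models explicitly. At a zero-dimensional cusp of type IV, the cone of the toric variety is spanned by the simple roots of the hyperbolic reflection group.

The criterion shows that such compactifications are rare.

\begin{teo}\label{T:bound}
Suppose that the conditions of Theorem~\ref{T:main} hold. Then $\calD$ is a ball or a domain of type IV.
\begin{enumerate}
\item In type IV, the group $\Gamma$ belongs, up to conjugacy, to one of finitely many commensurability classes, and $n\le20$ or $n=22$. Each of these dimensions $n\ge3$ occurs.
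\item If $\calD$ is a ball, then $n\le63$.
\end{enumerate}
\end{teo}

In particular, no Baily--Borel compactification as above of dimension at least $64$ is isomorphic, even abstractly, to a GIT quotient of a smooth variety. The same holds for the Satake compactification of $\mathcal A_g$ for $g\ge3$.

In most examples the period map is only birational, and it omits some of the branch divisors of $\calD\to X$. This is enough to force the same conclusions.

\begin{teo}\label{T:bir}
Let $Y$ be a projective variety of Fano type, for instance a GIT quotient of a projective space or of a Grassmannian. Suppose that there is a birational map $X^*\dashrightarrow Y$ that contracts no divisor other than branch divisors of $\calD\to X$. Then the conditions of Theorem~\ref{T:main} hold.
\end{teo}

Thus cubic fourfolds, with their $20$ moduli, come within two of the upper bound for such a period map in type IV.

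\begin{cor}\label{C:examples}
The conditions of Theorem~\ref{T:main} hold for the period spaces of cubic threefolds and of cubic fourfolds. They hold for the moduli space of polarized $K3$ surfaces of degree $2d$ if and only if $d\le2$.
\end{cor}

The pair consisting of $X^*$ and its orbifold branch divisor is always log canonical, by Mumford and Alexeev \cite{Mum,Ale}. Shen \cite{She25,She26} compared this pair with the corresponding pairs on GIT quotients, and Maeda--Odaka \cite{MO} used reflective modular forms to construct Fano examples. Closest to our local results is the theorem of Vinberg--Shvartsman \cite{VS}: a zero-dimensional cusp of type IV is a smooth point exactly when its stabilizer is a reflection group with simplicial chamber. For arbitrary chambers we use the orbit sums of Looijenga \cite{Loo80}, in the way that Lorenz \cite{Lor} treats multiplicative invariants of finite reflection groups. At the remaining boundary points we rely on Rains' proof \cite{Rai} of the Bernstein--Schwarzman conjecture (see also \cite{Loo76,BS}). The numbers in Theorem~\ref{T:bound}(1) come from Esselmann's work on reflective lattices \cite{Ess}.

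We begin in Section~\ref{S:example} with an example modeled on cubic surfaces. In Section~\ref{S:refl} we describe the reflections at the boundary and show that klt boundary points are reflective. The toric models are constructed in Section~\ref{S:local}, and glued to a smooth stack in Section~\ref{S:stack}. We prove Theorem~\ref{T:bound} in Section~\ref{S:bounds}, and Theorem~\ref{T:bir} and Corollary~\ref{C:examples} in Section~\ref{S:GIT}.

\begin{rem}
We do not prove that the stack in Theorem~\ref{T:main} can be chosen to be a global quotient. So reflectivity is necessary for $X^*$ to be a GIT quotient of a smooth variety, but we show that it is sufficient only \'etale locally. We also make no claim that the bound for balls is sharp.
\end{rem}

\section{A motivating example}\label{S:example}

Let $E$ be the elliptic curve with an automorphism of order $6$. The cone over $E$ with its polarization of degree one is the surface $b^2=a^3+s^6$, where $s,a,b$ have degrees $1,2,3$. Its local fundamental group is an infinite Heisenberg group, and it is not klt. Multiplying $s$ by a sixth root of unity is a reflection, and the ring of invariants is the polynomial ring $R=\CC[a,b]$.

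Now take the cone over $E^3$, which has the shape of a cusp of a four-dimensional ball quotient at neat level. Its quotient by the three commuting groups of reflections is
$$
\Spec\bigoplus_dR_d\otimes R_d\otimes R_d=\CC^6\git(\CC^*)^2.
$$
Here $(\lambda_1,\lambda_2,\lambda_3)$, with $\lambda_1\lambda_2\lambda_3=1$, acts on the $i$-th pair of coordinates by $(\lambda_i^2,\lambda_i^3)$. This is the torus action on the Luna slice of the $3A_2$ cubic surface in \cite[\S3]{CGHL}, obtained without any mention of cubics.

The transpositions of the three factors are reflections too. Dividing by them gives $\bigoplus_d\Sym^3R_d$, a polynomial ring with generators of degrees $2,3,6,6$. The blowup with these weights has exceptional divisor $\PP^3$, with discrepancy $16$ and top self-intersection $-1/216$. These are the invariants of the toroidal boundary computed in \cite[\S\S4--5]{CGHL}.

So the local GIT presentation can be read off from the reflection group. We will do the same at every reflective boundary point.

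\section{Reflections at the boundary}\label{S:refl}

\subsection{A necessary condition}
The boundary of $X^*$ has codimension at least two. Each $\xi\in\calD^*$ has a fundamental system of $\Gamma_\xi$-invariant neighborhoods $U$ such that $U\cap\calD$ is connected and $U/\Gamma_\xi$ embeds in $X^*$ as an open set \cite[\S4]{BB}. For a boundary point, $\Gamma_\xi$ is infinite.

\begin{pro}\label{P:klt}
If $X^*$ is of klt type, then every boundary point is reflective.
\end{pro}

\begin{proof}
Let $\Omega\subseteq U\cap\calD$ be the preimage of the smooth locus of $X$. It is connected. By the Chevalley--Shephard--Todd theorem, the stabilizer of a point of $\Omega$ is generated by reflections, so it lies in $W_\xi$. Hence $\Omega/W_\xi\to\Omega/\Gamma_\xi$ is a connected unramified Galois cover with group $\Gamma_\xi/W_\xi$.

The base of this cover differs from the smooth locus of $U/\Gamma_\xi$ in codimension at least two. Since $U$ is arbitrarily small, $\Gamma_\xi/W_\xi$ is a quotient of the regional fundamental group of $X^*$ at the image of $\xi$, that is, the fundamental group of the smooth locus of a small ball. For a klt singularity this group is finite \cite[Thm.~1]{Bra}.
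\end{proof}

\begin{lem}\label{L:domains}
If $\Gamma$ contains a reflection, then one of the following holds:
\begin{enumerate}
\item $\calD$ is a ball, and $\Gamma$ is commensurable with the projective unitary group of a lattice in a hermitian space $V$ of signature $(n,1)$ over an imaginary quadratic field;
\item $\calD$ is of type IV, and $\Gamma$ is commensurable with the projective orthogonal group of a lattice in a rational quadratic space $V$ of signature $(2,n)$.
\end{enumerate}
\end{lem}

\begin{proof}
A reflection $s$ either acts on a single factor of $\calD$, or exchanges two discs and acts trivially on the other factors. If $\calD$ is reducible, then $s$ acts trivially on some factor, as $n\ge3$. So do its commutators with $\Gamma\cap\Aut(\calD)^\circ$, and these are therefore trivial, since $\Gamma$ is irreducible. By Borel density $s$ centralizes $\Aut(\calD)^\circ$, which forces $s=1$. Thus $\calD$ is irreducible.

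An irreducible domain with a reflection is a ball or of type IV, and its reflections are induced by unitary or orthogonal reflections \cite{Got,Mes}. For balls, (1) is the standard description of the non-cocompact arithmetic lattices.

In type IV, as $X$ is not compact, $\Gamma$ is defined by a $\QQ$-form $\mathfrak g$ of $\mathfrak{so}(2,n)$. The eigenspace decomposition $\mathfrak g=\mathfrak h\oplus\mathfrak q$ for $s$ is rational. We have $\mathfrak h=\mathfrak{so}(\mathfrak q)$ for the Killing form on $\mathfrak q$, and the bracket $\bigwedge^2\mathfrak q\to\mathfrak{so}(\mathfrak q)$ is a non-zero rational multiple of the standard isomorphism. Hence $\mathfrak g=\mathfrak{so}(V)$, with $V$ the orthogonal sum of $\mathfrak q$ and a suitable rational line.
\end{proof}

\subsection{The two kinds of boundary points}
We now assume that $\Gamma$ is as in Lemma~\ref{L:domains}. A boundary point $\xi$ lies on the boundary component $F$ of a rational isotropic subspace $J\subseteq V$. A reflection with root $r$ fixes $\xi$ if and only if $r\in J^\perp$, and then it acts trivially on $J$. We write $\bar r$ for the image of $r$ in $J^\perp/J$, and recall the Siegel domain realizations of $\calD$ (see \cite{AMRT,Loo03}).

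We call $\xi$ a \emph{tube point} if $\calD$ is of type IV and $\dim J=1$. Then $\calD$ is the tube domain over a positive cone $C$ in the real space of $J^\perp/J$, of signature $(1,n-1)$. The group $\Gamma_\xi$ acts by real affine transformations. It is an extension of an arithmetic subgroup of $\mathrm O(J^\perp/J)$ by a lattice of translations.

In the other cases we call $\xi$ a \emph{Heisenberg point}. Then $F$ is a point or the upper half-plane, and $J^\perp/J$ is definite. Let $K$ be the complex vector space obtained from $J^\perp/J$ by extension of scalars. The domain $\calD$ is an open subset of $F\times K\times\CC$, with coordinates $(\tau,z,u)$, defined by a lower bound on $\operatorname{Im}u$.

The subgroup $N\subseteq\Gamma_\xi$ acting trivially on $J$ and $J^\perp/J$ has finite index. It is a central extension of a lattice of translations of $K$ by an infinite cyclic group of real translations of $u$. For each $\tau$ its commutator pairing is a Riemann form, and $(K\times\CC)/N$ is the complement of the zero section in the dual of an ample line bundle on an abelian variety. Writing out a reflection $v\mapsto v+c\,(v,r)r$ in these coordinates gives
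\begin{equation}\label{E:refl}
(\tau,z,u)\longmapsto(\tau,\ z+\varphi\,\bar r,\ u+a\varphi),\qquad \varphi=c\,(z,\bar r)+\psi(\tau),
\end{equation}
where the constant $a$ and the function $\psi$ come from the component of $r$ in $J$.

\begin{lem}\label{L:criterion}
\begin{enumerate}
\item A Heisenberg point is reflective if and only if the vectors $\bar r$, for the reflections in $\Gamma_\xi$, span $J^\perp/J$.
\item A tube point is reflective if and only if the linear parts of the reflections in $\Gamma_\xi$ generate a hyperbolic reflection group of finite covolume.
\item In type IV, if all tube points are reflective, then so are all boundary points.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), if the $\bar r$ do not span, then $W_\xi$ acts trivially on a non-zero quotient of $K$, on which $N$ acts with infinite image. The necessity in (2) is clear.

Conversely, the commutator of a reflection with any element of $\Gamma_\xi$ lies in $W_\xi$. When the $\bar r$ span, the commutators with translations generate a subgroup of finite index in the lattice of translations. This proves (2). It also proves (1), because a subgroup of $N$ whose image in that lattice has finite index contains non-trivial central elements.

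For (3), let $J$ be an isotropic plane, and choose a rational line $I\subseteq J$. Then $J/I$ is a cusp of the reflection group of finite covolume acting on $I^\perp/I$. Its stabilizer is a cocompact Euclidean reflection group, whose roots span $J^\perp/J$.
\end{proof}

\section{Local structure at reflective boundary points}\label{S:local}

Fix a reflective boundary point $\xi$ with image $x\in X^*$, and put $W=W_\xi$ and $G=\Gamma_\xi/W$. The normalization of $U/\Gamma_\xi$ in the finite cover $(U\cap\calD)/W$ has a single point over $x$. Let $A$ be its analytic local ring. By normality, $A$ is the ring of germs of $W$-invariant holomorphic functions on the sets $U\cap\calD$, and these germs are bounded. The group $G$ acts freely in codimension one, and
\begin{equation}\label{E:inv}
\widehat\calO_{X^*,x}=\widehat A^{\,G}.
\end{equation}
We will identify $\widehat A$ by the following observation.

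\begin{lem}\label{L:dense}
Let $R$ be a complete Noetherian local $\CC$-algebra of dimension $n$, with residue field $\CC$. A homomorphism $A\to R$ with dense image induces an isomorphism $\widehat A\cong R$.
\end{lem}

\begin{proof}
The map $\widehat A\to R$ is surjective on cotangent spaces, hence surjective. Since $A$ is normal, $\widehat A$ is a domain of dimension $n$, so the kernel is zero.
\end{proof}

We write $\ee(t)=\exp(2\pi\sqrt{-1}\,t)$.

\subsection{Tube points}
Let $M$ be the lattice of translations contained in $W$. The group $W/M$ acts on $M$ as a reflection group of finite covolume. Choose a chamber, with primitive simple roots $\alpha_1,\dots,\alpha_b\in M$. Finite covolume means that the cone
$$
\Pi=\{y\in M_\RR:(\alpha_i,y)\ge0\text{ for all }i\}
$$
lies in $\overline C$. We set $\sigma=\{m\in M^\vee:\langle m,\alpha_i\rangle\ge0\text{ for all }i\}$, so that $\sigma$ lies in the closed dual cone $C^\vee$.

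\begin{pro}\label{P:tube}
We have $\widehat A\cong\CC[[\sigma]]$. This is the completion at the fixed point of the affine toric variety whose cone is spanned by $\alpha_1,\dots,\alpha_b$.
\end{pro}

\begin{proof}
Choose reflections $s_i\in W$ lifting the simple reflections. Then $s_i(z)=z-\ell_i(z)\alpha_i$, where $\ell_i$ is a real affine function with linear part $2(\alpha_i,\cdot)/(\alpha_i,\alpha_i)\in M^\vee$. Put
$$
q^m=\ee(\langle m,z\rangle),\qquad t_i=\ee(-\ell_i(z)),\qquad a_{ik}=2(\alpha_i,\alpha_k)/(\alpha_k,\alpha_k).
$$
Then $(a_{ik})$ is a generalized Cartan matrix, and
\begin{equation}\label{E:action}
q^m\circ s_i=q^m\,t_i^{\langle m,\alpha_i\rangle},\qquad t_k\circ s_i=t_k\,t_i^{-a_{ik}}.
\end{equation}
Fix $v\in M$ in the interior of $\Pi$, and call $\langle m,v\rangle$ the \emph{height} of $q^m$. Each $t_i$ is a constant multiple of a monomial of positive height. Only finitely many $m\in M^\vee\cap C^\vee$ have height below a given bound.

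Let $R$ be the ring of $W$-invariant formal series supported in $M^\vee\cap C^\vee$, with the topology given by the height. By \eqref{E:action}, the terms of lowest height in an element of $R$ have their exponents in $\sigma$. Hence any family of elements of $R$ of the form
\begin{equation}\label{E:basis}
q^m+(\text{terms of larger height}),\qquad m\in\sigma,
\end{equation}
is a topological basis. We construct such a family that is multiplicative.

Let $Q$ be the abstract root lattice of $(a_{ik})$, with basis $\beta_1,\dots,\beta_b$ and action $s_i\beta_k=\beta_k-a_{ik}\beta_i$. Let $\omega_j$ be fundamental weights, so that $s_i\omega_j=\omega_j-\delta_{ij}\beta_i$, and let $O_j$ be the Weyl group orbit of $\omega_j$. For $\lambda\in O_j$, the difference $\omega_j-\lambda$ is a non-negative integral combination of the $\beta_i$ \cite[Prop.~3.12]{Kac}. For $\beta=\sum n_i\beta_i$ put $t^\beta=\prod t_i^{n_i}$. By \eqref{E:action} we have $t^\beta\circ s_i=t^{s_i\beta}$. Define
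$$
u_j=\sum_{\lambda\in O_j}t^{\omega_j-\lambda},\qquad
\theta_m=q^m\prod_{j=1}^bu_j^{\langle m,\alpha_j\rangle}\quad(m\in\sigma).
$$
These sums have finitely many terms of each height, and $\theta_m$ has the form \eqref{E:basis}.

The reflection $s_i$ takes the term $t^{\omega_j-\lambda}$ to $t_i^{-\delta_{ij}}t^{\omega_j-s_i\lambda}$. In the expanded product $\theta_m$, these factors cancel the factor $t_i^{\langle m,\alpha_i\rangle}$ in \eqref{E:action}. So $s_i$ permutes the terms of $\theta_m$, and $\theta_m$ is invariant. Every orbit in its support contains an element of minimal height, and that element lies in $\sigma$. The support is therefore contained in $C^\vee$, and $\theta_m\in R$. Since $\theta_m\theta_{m'}=\theta_{m+m'}$, we obtain an isomorphism of topological rings $R\cong\CC[[\sigma]]$. This ring has dimension $n$.

Elements of $A$ are bounded near $\xi$, so Fourier expansion gives a homomorphism $A\to R$. For $m\in\sigma$, the stabilizer of $m$ in $W/M$ is generated by the $s_i$ with $\langle m,\alpha_i\rangle=0$, and these fix $q^m$. The sum of the distinct functions $q^m\circ w$, for $w\in W$, thus has the form \eqref{E:basis}. Its coefficients have absolute value one and its support lies in $C^\vee$, so it converges on $\calD$. The image of $A$ is therefore dense, and Lemma~\ref{L:dense} applies.
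\end{proof}

\subsection{Heisenberg points}
Here we use the following result, which is the second main theorem of \cite[\S2.1]{Rai} in characteristic zero.

\begin{teo}[Rains]\label{T:rains}
Let $\calL$ be an ample line bundle on a complex abelian variety $B$, and let $T$ be the complement of the zero section in $\calL^{-1}$. Let $H$ be a finite group of automorphisms of $(B,\calL)$ acting irreducibly on the Lie algebra of $B$. Suppose that the group of all lifts of elements of $H$ to the universal cover of $T$ is generated by reflections. Then $\bigoplus_{k\ge0}H^0(B,\calL^k)^H$ is a polynomial ring.
\end{teo}

\begin{pro}\label{P:heis}
At a reflective Heisenberg point, $\widehat A$ is the completion of a normal affine toric variety at its fixed point.
\end{pro}

\begin{proof}
Decompose $K=K_1\oplus\dots\oplus K_l$ orthogonally into irreducible representations of the finite reflection group $W/(W\cap N)$. Each vector $\bar r$ lies in one of the $K_i$. Let $W_i$ be generated by the reflections with $\bar r\in K_i$. By \eqref{E:refl}, an element of $W_i$ changes only $z_i$ and $u$, by amounts that depend only on $\tau$ and $z_i$. So the $W_i$ commute with each other, they generate $W$, and $W_i$ acts on $F\times K_i\times\CC$.

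For each $\tau$ the group $W$ acts cocompactly on $K$. Hence $N_i=N\cap W_i$ acts on $K_i$ through a lattice of translations. The commutator pairing restricts to a Riemann form on this lattice, so $N_i$ contains non-trivial translations of $u$. Rescale $u$ so that its translations in $W$ form the group $\ZZ$, and let $e_i\ZZ$ be the subgroup of those in $W_i$.

The quotient $(F\times K_i\times\CC)/N_i$ is the complement of the zero section in $\calL_i^{-1}$, for a relatively ample line bundle $\calL_i$ on a family of abelian varieties $\pi_i$ over $F$. Put
$$
\calR_{i,k}=(\pi_{i*}\calL_i^k)^{W_i/N_i},\qquad\calR_i=\bigoplus_{k\ge0}\calR_{i,k}.
$$
The sections of $\calR_{i,k}$ are the $W_i$-invariant functions $\theta(\tau,z_i)\,\ee(ku/e_i)$. These sheaves are locally free, and their formation commutes with restriction to a fiber.

The group $W_i$ is generated by reflections, so by Theorem~\ref{T:rains} the fiber of $\calR_i$ at $\xi$ is a polynomial ring on $\dim K_i+1$ homogeneous generators. Lift these generators to the stalk at $\xi$. By Nakayama's lemma in each degree, the stalk is the polynomial algebra over $\calO_{F,\xi}$ on the lifts.

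A function is $W$-invariant if and only if it is invariant under each $W_i$. By the K\"unneth formula, the $W$-invariant functions of the form $\theta(\tau,z)\,\ee(du)$ are the sections of $\bigotimes_i\calR_{i,de_i}$. Consequently
$$
\bigoplus_{d\ge0}\Bigl(\bigotimes_i\calR_{i,de_i}\Bigr)_\xi=\calO_{F,\xi}\otimes\CC[\sigma].
$$
Here $\sigma$ consists of the monomials in all the generators whose degree in the $i$-th set is $de_i$, for an integer $d$ independent of $i$. It is the intersection of an orthant with a lattice, so it is a normal semigroup. Its rank is $\sum(\dim K_i+1)-(l-1)=\dim K+1$.

Let $R$ be the completion of this ring at its homogeneous maximal ideal. It is toric, of dimension $\dim F+\dim K+1=n$. Fourier--Jacobi expansion in $u$ gives a homomorphism $A\to R$ whose image contains $\calO_{F,\xi}\otimes\CC[\sigma]$. We conclude by Lemma~\ref{L:dense}.
\end{proof}

\begin{rem}
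The degree $d$ in this proof is the order of vanishing along the toroidal boundary. It gives the generators weights determined by the reflection group, such as $2$ and $3$ in Section~\ref{S:example}. The Kirwan blowup gives all coordinates of the slice the same weight. This difference is what \cite{CGHL} detects for cubic surfaces.
\end{rem}

\section{The smooth stack and the proof of Theorem~\ref{T:main}}\label{S:stack}

We now glue the quotient presentations of Cox \cite{Cox}, in the spirit of the canonical stacks of \cite{GS}. By a \emph{chart} over a normal variety $Z$ we mean a morphism $[Y/H]\to Z$ with the following properties:
\begin{itemize}
\item $H$ is a linear algebraic group whose identity component is a torus;
\item $Y$ is smooth and affine over $Z$, and $Y\git H=Z$;
\item the morphism is an isomorphism over an open subset of $Z$ whose preimage has complement of codimension at least two.
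\end{itemize}
Charts pull back to charts under \'etale morphisms.

\begin{lem}\label{L:exist}
A variety that is toric up to finite quotients has charts \'etale locally.
\end{lem}

\begin{proof}
Consider a completed local ring $R^G$. Write the toric variety as $T=\CC^b\git S$ by the Cox construction. Thus $S$ is diagonalizable, and $[\CC^b/S]\to T$ is a chart. Put $P=\CC[x_1,\dots,x_b]\otimes_{\CC[T]}R$. This is a regular ring, graded by the characters of $S$, with a unique maximal homogeneous ideal $\mathfrak n=(x_1,\dots,x_b)$.

Divisorial $R$-modules correspond to graded invertible $P$-modules, and these are free by the graded Nakayama lemma. So $\Cl(R)$ is the character group of $S$, and $P$ is a Cox ring of $R$. Two Cox rings differ by a class in $\operatorname{Ext}^1(\Cl(R),R^\times)$, and this group vanishes since $R^\times$ is divisible. Hence every element of $G$ lifts to an automorphism of $P$ permuting the graded pieces. The lifts form an extension of $G$ by
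$$
\Hom(\Cl(R),R^\times)=S\times\Hom(\Cl(R),1+\mathfrak m_R).
$$
The second factor is a $\QQ$-vector space, so it has no higher $G$-cohomology. The group of lifts therefore contains an extension $H$ of $G$ by $S$.

The group $H$ is reductive and preserves $\mathfrak n$. An equivariant section of $\mathfrak n\to\mathfrak n/\mathfrak n^2$ gives new coordinates $x_i$, of the same degrees, in which $H$ acts linearly. Then $R^G$ is the completion of $\CC^b\git H=T/G$ at the origin. The fixed loci of $G$ in $T$ are cones, so $G$ acts freely in codimension one on $T$. Thus $[\CC^b/H]\to T/G$ is a chart. By Artin approximation \cite[Cor.~2.6]{Art}, the given variety and $T/G$ have a common \'etale neighborhood at the two points, and we pull the chart back to it.
\end{proof}

\begin{lem}\label{L:unique}
Any two charts over $Z$ are isomorphic over $Z$, and the isomorphism is unique up to a unique $2$-isomorphism.
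\end{lem}

\begin{proof}
Let the charts be $[Y/H]$ and $[Y'/H']$. The open sets in the definition have complements of codimension at least two in $Z$, since a prime divisor of $Z$ is generically Cartier and the charts are surjective. So we may use the same open set $Z^\circ$ for both. Let $Y^\circ$ be its preimage in $Y$.

The map $Y^\circ\to Z^\circ\subseteq[Y'/H']$ is given by an $H$-equivariant $H'$-torsor on $Y^\circ$, together with a map from the torsor to $Y'$. In a strict henselization of $Y$, the preimage of $Y^\circ$ is simply connected by purity, and has trivial Picard group. As $H'$ is an extension of a finite group by a torus, the torsor is trivial there. Hence its relative affine hull over $Y$ is an $H$-equivariant $H'$-torsor extending it. The map to $Y'$ extends by normality, because $Y'$ is affine over $Z$.

We obtain a morphism $[Y/H]\to[Y'/H']$ over $Z$. Isomorphisms of $H'$-torsors also extend uniquely from $Y^\circ$ to $Y$, which gives the uniqueness. Exchanging the two charts produces the inverse.
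\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
A quasi-projective good moduli space of a smooth Artin stack with affine diagonal is of klt type \cite{BGLM}. This is $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is Proposition~\ref{P:klt}.

Assume (3). Then $\Gamma$ contains reflections, so Lemma~\ref{L:domains} applies. At boundary points, (4) follows from \eqref{E:inv} and Propositions~\ref{P:tube} and \ref{P:heis}. At interior points it follows from the Chevalley--Shephard--Todd theorem, with $R$ regular.

Assume (4). By Lemma~\ref{L:exist} there are charts over an \'etale cover of $X^*$. By Lemma~\ref{L:unique} they carry descent data, whose compatibilities hold by uniqueness. They glue to an Artin stack over $X^*$. It is smooth and of finite type, has affine diagonal, and has good moduli space $X^*$, since all of this can be checked \'etale locally on $X^*$. This proves (1).
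\end{proof}

\section{Proof of the dimension bounds}\label{S:bounds}

We prove Theorem~\ref{T:bound}. Its first assertion follows from Lemma~\ref{L:domains}.

\subsection{Domains of type IV}
Since $\dim V\ge5$, Meyer's theorem gives a rational isotropic line $I\subseteq V$. By Lemma~\ref{L:criterion}(2), the space $I^\perp/I$ contains a reflective hyperbolic lattice of rank $n$, that is, a lattice whose reflections generate a subgroup of finite index in its orthogonal group.

Such lattices exist only for $n\le20$ and $n=22$, by Esselmann \cite{Ess}. In each rank $n\ge3$ there are finitely many up to scaling, by Nikulin (see \cite{Nik,ABSW}). The space $V$ is the sum of $I^\perp/I$ and a hyperbolic plane. So $V$ has finitely many possible similarity classes, and $\Gamma$ has finitely many possible commensurability classes.

For the examples we take $\Gamma$ to be the image of $\mathrm O^+(L)$ for a lattice $L$. By Lemma~\ref{L:criterion}, it suffices that for every primitive isotropic $e\in L$, the lattice $e^\perp/e$ be reflective and lift to an orthogonal summand of $L$.

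For $3\le n\le20$ take the odd unimodular lattice $L=I_{2,n}$. Each $e^\perp/e$ is unimodular and splits off. It is $I_{1,n-1}$, $II_{1,9}$ or $II_{1,17}$, and these are reflective \cite{Vin,VK}.

For $n=22$ take $L=II_{1,1}^{\oplus2}\oplus D_{20}(-1)$. Its discriminant quadratic form has no non-zero isotropic element, so every $e$ lies in a summand $II_{1,1}$. The complement is in the genus of $II_{1,1}\oplus D_{20}(-1)$, which has one class. This is the even sublattice of $I_{1,21}$, and it is reflective \cite{Bor}. \qed

\subsection{Balls}
We adapt to hermitian lattices the idea, familiar from real reflection groups, of splitting off a summand such as the Leech lattice. Let $\calO$ be the ring of integers of the imaginary quadratic field, and $h$ the hermitian form. Write $P^\#$ for the dual of a hermitian lattice $P$. For a conjugation-invariant ideal $\mathfrak s$, the lattice is \emph{$\mathfrak s$-modular} if $P=\mathfrak sP^\#$. Let $H_p(\mathfrak s)$ be the $\mathfrak s$-modular lattice over $\calO\otimes\ZZ_p$ of rank two that is spanned by two isotropic vectors.

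\begin{lem}\label{L:summand}
For every $\mathfrak s$ there is a positive definite lattice $\Lambda_0$ of rank $24$ or $32$ such that:
\begin{enumerate}
\item for every prime $p$, the lattice $\Lambda_{0,p}$ is an orthogonal sum of copies of $H_p(\mathfrak s)$;
\item every $\calO$-linear endomorphism of $\Lambda_0$ of rank one has operator norm greater than $2$.
\end{enumerate}
\end{lem}

\begin{proof}
The standard positive definite space of dimension four has determinant $1$, so it is hyperbolic at every finite prime. It therefore contains a lattice $P$ with $P_p\cong H_p(\mathfrak s)^{\oplus2}$ for all $p$.

For a definite modular lattice, let $\mu$ be the minimum of $\|\phi\|^2=\operatorname{tr}(\phi^*\phi)$ over the endomorphisms $\phi$ of rank one. By modularity $\phi^*$ is again an endomorphism, so $\mu$ is a positive integer. The endomorphisms of $P$ of rank one are the tensors $x\otimes y$, with $x\in\mathfrak aP$ and $y\in\mathfrak a^{-1}\Hom_\calO(P,\calO)$ non-zero, for a fractional ideal $\mathfrak a$. Their norm is $|x||y|$.

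Let $L_0$ be a positive definite even unimodular $\ZZ$-lattice of rank at most $43$, with minimal norm $m_0$. By Kitaoka's theorem \cite[Thm.~7.1.1]{Kit}, tensoring with $L_0$ multiplies the minimal norm of any positive definite lattice by $m_0$. Hence $\mu(P\otimes_\ZZ L_0)=m_0^2\,\mu(P)$, and likewise for the summands of $P$.

If $\mu(P)\ge2$, take $\Lambda_0=P\otimes E_8$, which has $\mu\ge8$. If $\mu(P)=1$, then some $\phi^*\phi$ is an orthogonal projection of rank one. So $P$ has an orthogonal summand $P_1$ of rank one, and we take for $\Lambda_0$ the tensor product of $P_1$ with the Leech lattice, which has $\mu=16$. This gives (2).

In both cases $L_0\otimes\ZZ_p$ is a sum of hyperbolic planes. Thus $\Lambda_{0,p}$ is $\mathfrak s$-modular and is the direct sum of two totally isotropic sublattices. This gives (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bound}(2)]
Suppose that $n\ge64$. We find a cusp that is not reflective.

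Let $\widetilde\Gamma$ be the group of elements of $\mathrm U(V)$ whose image lies in $\Gamma$ and whose determinant is a root of unity. It is arithmetic. Every reflection in $\Gamma$ is induced by a similitude of $V$, and dividing by the eigenvalue of multiplicity $n$ gives a unitary reflection in $\widetilde\Gamma$.

Choose $\Lambda$ maximal among the integral lattices invariant under $\widetilde\Gamma$. For a prime $p$, let $\mathfrak p$ be the product of the primes of $\calO$ above $p$. The lattice $\Lambda+(\mathfrak p^{-1}\Lambda\cap\mathfrak p\Lambda^\#)$ is integral and invariant, so it equals $\Lambda$. Hence $\mathfrak p\Lambda_p^\#\subseteq\Lambda_p$, and $\Lambda_p$ is the orthogonal sum of a unimodular and a $\mathfrak p$-modular lattice.

One of these two summands has rank at least $33$. A local modular lattice of rank at least three splits off a hyperbolic plane of the same scale \cite{Jac}. So there is an ideal $\mathfrak s$ such that $H_p(\mathfrak s)^{\oplus16}$ is an orthogonal summand of $\Lambda_p$ for all $p$. Take $\Lambda_0$ as in Lemma~\ref{L:summand}.

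We claim that $\Lambda_0$ is an orthogonal summand of $\Lambda$. By the classification of hermitian spaces we may write $V=(\Lambda_0\otimes\QQ)\perp V'$. By Witt's theorem there are $g_p\in\mathrm U(V_p)$, almost all trivial, such that $\Lambda_{0,p}$ is an orthogonal summand of $g_p\Lambda_p$. Multiplying by elements of $\mathrm U(V'_p)$, we may assume that $\det g_p=1$. Strong approximation for $\mathrm{SU}(V)$ now proves the claim.

The space $V'$ is indefinite of dimension at least $33$, so it contains an isotropic vector $e\neq0$. Let $s\in\widetilde\Gamma$ be a reflection with root $r\in e^\perp$ and non-trivial eigenvalue $\zeta$. Write $r=r_0+r'$, with $r_0\in\Lambda_0\otimes\QQ$ and $r'\in V'$. As $r'\in e^\perp$, we have $h(r',r')\ge0$.

Suppose that $r_0\ne0$. Restricting $1-s$ to $\Lambda_0$ and projecting back to $\Lambda_0$ gives an endomorphism of rank one, with operator norm
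$$
|1-\zeta|\,\frac{h(r_0,r_0)}{h(r,r)}\le2.
$$
This contradicts Lemma~\ref{L:summand}. So all roots at the cusp $e$ are orthogonal to $\Lambda_0$, and by Lemma~\ref{L:criterion}(1) this cusp is not reflective.
\end{proof}

\section{Birational GIT models and the moduli of $K3$ surfaces}\label{S:GIT}

\begin{proof}[Proof of Theorem~\ref{T:bir}]
That projective GIT quotients of Fano manifolds are of Fano type is shown in \cite{BGLM}. Since $Y$ is of Fano type, there is a klt pair $(Y,\Delta_Y)$ with $K_Y+\Delta_Y\sim_\QQ0$. Choose a rational $k$-canonical form $\omega$ with divisor $-k\Delta_Y$, and put $\Delta'=-\frac1k\operatorname{div}_{X^*}(\omega)$.

Then $K_{X^*}+\Delta'\sim_\QQ0$. The log discrepancy of a divisor $E$ over $X^*$ with respect to $\Delta'$ is $1+\operatorname{ord}_E(\omega)/k$, which is positive since it can be computed on $Y$. The negative coefficients of $\Delta'$ occur only on contracted divisors, hence only on branch divisors.

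Let $\Delta=\sum(1-1/m_i)\Delta_i$ be the orbifold branch divisor, with $m_i$ the ramification indices. Then $K_{X^*}+\Delta$ is $\QQ$-Cartier and $(X^*,\Delta)$ is log canonical \cite[Thm.~3.4]{Ale}. For small rational $\varepsilon>0$ the divisor $(1-\varepsilon)\Delta+\varepsilon\Delta'$ is effective, and all its log discrepancies are positive. So $X^*$ is of klt type.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:examples}]
For cubic threefolds, cubic fourfolds, plane sextics and quartic surfaces, the period map from the GIT quotient is birational. Its inverse contracts only the following divisors:
\begin{itemize}
\item for cubic threefolds, the chordal divisor, fixed by reflections of order three \cite{ACT11};
\item for cubic fourfolds, the determinantal divisor, fixed by the reflections in long roots \cite{Laz10,Loo09};
\item for $K3$ surfaces, the unigonal divisor in degree $2$, and the unigonal and hyperelliptic divisors in degree $4$, all of which are branch divisors \cite{Sha,Loo03,LO}.
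\end{itemize}
So Theorem~\ref{T:bir} applies in these four cases.

It remains to find a boundary point that is not reflective for $K3$ surfaces of degree $2d\ge6$. Write the period lattice as
$$
L=II_{1,1}\oplus II_{1,17}\oplus\ZZ h,\qquad h^2=-2d,\qquad II_{1,17}=II_{1,1}\oplus D_{16}^+(-1).
$$
The elements of $\Gamma$ are induced by isometries that act trivially on $L^\vee/L$. So a reflection of $L$ whose image lies in $\Gamma$ acts on $L^\vee/L$ by $\pm1$.

We write vectors of $II_{1,17}$ as $(a,b,\nu)$, with $\nu\in D_{16}^+$ and norm $2ab-\nu^2$. Let $\lambda=(\frac12,\dots,\frac12)$ if $d$ is even, and $\lambda=(-\frac32,\frac12,\dots,\frac12)$ if $d$ is odd. Then $\lambda^2$ is $4$ or $6$ respectively, so there is an integer $m$ for which the primitive vector $w=(2,m,\lambda)$ has norm $2d$.

Let $J$ be spanned by $w+h$ and a primitive isotropic vector of the first summand of $L$. Then $J^\perp/J$ is isomorphic to the negative definite lattice $K=w^\perp\subseteq II_{1,17}$, of rank $17$. As $w$ is primitive, $J$ lies in a summand $II_{1,1}^{\oplus2}$ of $L$. Hence $K^\vee/K=L^\vee/L$, compatibly with the isometries fixing $J$.

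We compute the $(-2)$-vectors $(a,b,\nu)$ of $K$. Eliminating $b$ from $2ab-\nu^2=-2$ and $am+2b=\nu\cdot\lambda$ gives
$$
(2\nu-a\lambda)^2+2da^2=8.
$$
As $d\ge3$, we have $|a|\le1$. If $|a|=1$, all sixteen coordinates of $2\nu-a\lambda$ lie in $\frac12+\ZZ$, so the left side is at least $10$. Thus $a=0$, and $\nu$ is a root of $D_{16}$ with $\nu\cdot\lambda$ even. These vectors form a root system $A_{15}$. Its orthogonal complement $K_0\subseteq K$ has rank two and contains no $(-2)$-vector.

Every reflection of $K$ preserves $A_{15}$, so its root lies in the span of $A_{15}$ or in that of $K_0$. Suppose that the boundary points given by $J$ are reflective. By Lemma~\ref{L:criterion}(1), there are two distinct reflections of $K$ with roots in $K_0$, each acting on $K^\vee/K$ by $\pm1$. One of them, or their product, is an isometry $\rho\ne1$ acting trivially on $K^\vee/K$.

Let $K_1\subseteq K_0$ be the orthogonal complement in $K$ of the fixed lattice of $\rho$, and let $k\in\{1,2\}$ be its rank. Since $K^\vee$ projects onto $K_1^\vee$, we have $(1-\rho)K_1^\vee\subseteq K_1$. Therefore
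$$
|\det K_1|\le\det(1-\rho|_{K_1})\le2^k.
$$
An even negative definite lattice of rank $k\le2$ with $|\det|\le2^k$ contains a $(-2)$-vector. This is a contradiction.
\end{proof}

\end{document}
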